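# Markovian models of lattice actions: entropy growth, extender sets and the area law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which $\mathbb Z^d$-actions, $d\ge2$, have Markovian models. We show that a free measure-preserving action generated by partitions whose entropy on cubes of side $n$ is $O(n^\alpha)$, for some $\alpha<d-1$, is isomorphic to a finite-state Markov random field. Every Markov random field of zero entropy satisfies this bound with $\alpha=d-1$, and we show that the bound with $\alpha=d-1$ is not sufficient. We also prove a topological counterpart in arbitrary entropy: a subshift with $\exp(O(n^\alpha))$ extender sets, $\alpha<d-1$, is a factor of a subshift of the same entropy with the strong topological Markov property. As an application, for $d\geq 3$ every free measure-preserving $\mathbb Z^d$-action by diffeomorphisms of a compact manifold is isomorphic to a Markov random field.

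**Key words and phrases:** Markov random fields, topological Markov properties, slow entropy, asymptotic pairs, extender sets.

**MSC2020:** *Primary:* 37A35, 60G60. *Secondary:* 37A15, 37B10, 37B51.

## 1. Introduction

Barbieri, García-Ramos and Li [1] showed that the strong topological Markov property (strong TMP) imposes a close relation between entropy and asymptotic pairs. They found this property in many algebraic actions and in the supports of all Markov random fields. Here we consider the inverse problem: which dynamical systems admit a Markovian model?

In dimension one there are very few. A stationary finite-state Markov random field on $\mathbb Z$ is a Markov chain [5]. If it is ergodic, it is therefore isomorphic to the product of a Bernoulli shift and a finite rotation [8]. In particular, no free action of zero entropy occurs.

In higher dimensions the situation is different. Ledrappier [15] found a mixing Markov random field of zero entropy, and Hoffman [10] found one which is K but not Bernoulli. Making a $\mathbb Z^{d-1}$-process constant in an extra direction always gives a Markov random field, although the action is not free; see [1, Section 3.3] and [6]. We know of no earlier general criterion for a free action to be isomorphic to a Markov random field.

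The Markov property forces all the information shared by a cube and its complement to be visible on the boundary of the cube. We call this restriction the **area law**. To make it an isomorphism invariant, let $T$ be a probability measure preserving (p.m.p.) action of $\mathbb Z^d$. For a finite partition $\mathcal P$, let $H_n(\mathcal P)$ be the entropy of the join of its translates over a cube of side $n$. The **entropy exponent** $\kappa(T)$ is the infimum of those $\alpha>0$ for which the finite partitions with $H_n(\mathcal P)=O(n^\alpha)$ generate the $\sigma$-algebra. It is a relative of the slow entropy of Katok and Thouvenot [13].

Our main result says that in zero entropy, apart from one critical value, this number decides whether a Markov model exists.

**Theorem 1.1.** *Let $d\ge2$ and let $T$ be a free p.m.p. action of $\mathbb Z^d$ with zero entropy.*

1. *If $\kappa(T)<d-1$, then $T$ is isomorphic to a finite-state Markov random field. The field can be chosen so that its support has the strong TMP and no off-diagonal asymptotic pairs.*
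2. *If $\kappa(T)>d-1$, then $T$ is not isomorphic to any finite-state Markov random field.*
3. *Both possibilities occur among free ergodic actions with $\kappa(T)=d-1$.*

No mixing, computability or algebraic hypothesis is made. Ornstein and Weiss [17] proved that an ergodic transformation of finite entropy has a generator whose distant past and future together determine the present. Part (1) gives a much more local form of determinism: the symbols in every finite set are determined by the adjacent symbols.

The second result allows positive entropy. Two patterns of a subshift $X$ on the same cube have the same **extender set** if exactly the same exterior configurations complete them to points of $X$ [12, 16]. Let $e_X(n)$ be the number of extender sets for the cube of side $n$. A $\mathbb Z$-subshift is sofic exactly when $e_X$ is bounded, and a $\mathbb Z^d$-subshift with the strong TMP satisfies $\log e_X(n)=O(n^{d-1})$.

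**Theorem 1.2.** *Let $d\ge2$ and let $X$ be a $\mathbb Z^d$-subshift such that*
$$\sum_{k\geq 0}2^{-k(d-1)}\log e_X(2^k)<\infty.$$
*Then $X$ is a factor of a subshift which has the strong TMP and the same topological entropy as $X$.*

The exponent $d-1$ is again optimal (Example 6.4).

Hierarchical constructions which pass information between scales are familiar from the theory of sofic shifts. Sufficient conditions for soficity with information bounds below surface order appear in [4, 7, 19]. They require computability assumptions, and they produce extensions rather than isomorphisms. The device of assigning different lines to different scales, which we use for Theorem 1.2, also occurs for tensor networks [3].

Theorem 1.1 presents two further difficulties. The hierarchy must be found inside the given action without raising the entropy exponent to $d-1$. Also, the Markov property compares configurations whose hierarchies are unrelated, along boundaries of arbitrary shape. We deal with these in Lemma 4.1 and Proposition 3.2 respectively.

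Our results fall short of a full classification. They give no criterion at the critical exponent, and they do not describe all Markov random fields of positive entropy. We do not address the questions left open in [1].

The paper is organized as follows. Section 2 fixes the terminology. In Section 3 we construct codes whose errors form large connected sets. Theorem 1.1(1) is proved in Section 4 and Theorem 1.2 in Section 5. Section 6 contains the area law and the examples, which complete the proof of Theorem 1.1. Applications are given in Section 7.

## 2. Preliminaries

Throughout, $d\ge2$, alphabets are finite, probability spaces are standard, and logarithms are in base $2$. We write $|v|$ for the supremum norm, $B_r=\{v\in\mathbb Z^d:|v|\le r\}$ and $Q_n=\{0,\dots,n-1\}^d$.

Two sites are **adjacent** if their distance is $1$, and connectedness refers to this relation. The set of sites outside $A$ which are adjacent to $A$ is denoted by $\partial A$. A **$j$-line** of a box is a maximal segment in it parallel to the basis vector $e_j$. The letter $C$ denotes constants which may change from line to line.

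### 2.1. Markovian properties

A shift-invariant probability measure on $\Lambda^{\mathbb Z^d}$ is a **Markov random field** if, for every finite $A$, the restrictions to $A$ and to its complement are conditionally independent given the restriction to $\partial A$.

A subshift $Y$ is a **topological Markov field** if the following holds. Whenever $A$ is finite and $y,y'\in Y$ agree on $\partial A$, the configuration equal to $y'$ on $A$ and to $y$ elsewhere belongs to $Y$.

Allowing boundaries of any fixed thickness gives the Markovian measures and the subshifts with the strong TMP of [1, Corollary 3.8 and Section 3.3]. A higher block recoding reduces these notions to the ones above.

**Definition 2.1.** A set $Y$ of configurations is **frozen** if, for all $y,y'\in Y$, the disagreement set $\{v:y_v\ne y'_v\}$ has no finite connected component.

Equivalently, agreement on $\partial A$ implies agreement on $A$ for every finite $A$. This condition passes to the closure of $Y$. A frozen subshift is a topological Markov field without off-diagonal asymptotic pairs, and every invariant measure on it is a Markov random field.

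### 2.2. Entropy

The **$\mathcal P$-name** of $x$ is the configuration $v\mapsto\mathcal P(T^vx)$. The partitions with $H_n(\mathcal P)=O(n^\alpha)$ are closed under joins and translations. Hence, if $\alpha>\kappa(T)$, some increasing sequence of them separates the points of a conull set.

We use two elementary facts about a discrete random variable $Z$. First, $H(Z)$ is at most the expected length of any prefix-free description of $Z$. Second, by Markov's inequality, for every $t>0$ there is a set of at most $2^t$ values which contains $Z$ with probability at least $1-H(Z)/t$.

## 3. Codes with connected disagreement sets

In this section we prove Proposition 3.2, which stores an amount of information of surface order in a cube. We start with a symmetric version of the classical tensor product codes.

**Lemma 3.1.** *Let $D\ge1$ and $0<\varepsilon<1/2$. For every large enough prime $q$ there is $c>0$ with the following property. For all large $s$ there is a linear space $\mathcal A_s$ of at least $2^{cs^{D-1}}$ patterns $\{0,\dots,s-1\}^D\to\mathbb F_q^D$ such that:*

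1. *the $j$-th component of each pattern is constant on every $j$-line;*
2. *for each nonzero pattern and each $j$, the $j$-th component is nonzero on at least a proportion $1-\varepsilon$ of the $j$-lines;*
3. *each nonzero pattern has connected support.*

*Proof.* For $D=1$ take the constant patterns. Let $D\ge2$. Choose $\delta>0$ with $(1-\delta)^{D-1}\ge1-\varepsilon$, and assume $q^{\delta/2}>2$.

Put $r=\lfloor\delta s/2\rfloor$. Under a uniformly random linear map $\mathbb F_q^r\to\mathbb F_q^s$, the image of a given nonzero vector has at least $\delta s$ zeros with probability at most $2^sq^{-\delta s}$. By a union bound, there is an $r$-dimensional subspace $V\subset\mathbb F_q^s$ whose nonzero vectors have fewer than $\delta s$ zeros.

Regard the symmetric tensors in $V^{\otimes(D-1)}$ as functions $a$ on $\{0,\dots,s-1\}^{D-1}$. They form a space of dimension at least $r^{D-1}/(D-1)!$. To $a$ we associate the pattern
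$$u\mapsto\big(a(\hat u_1),\dots,a(\hat u_D)\big),$$
where $\hat u_j$ is $u$ with its $j$-th coordinate deleted. Then (1) holds.

Let $a\ne0$, and join two points of its support if they differ in one coordinate. The restriction of $a$ to each axis-parallel line belongs to $V$. Changing the coordinates one after another, we see that each component of this graph has density at least $(1-\delta)^{D-1}>1/2$. This proves (2) and shows that the graph is connected.

Call a $j$-line marked if the $j$-th component of the pattern is nonzero on it. By symmetry of $a$, a coordinate plane with directions $i,j$ contains a marked $i$-line if and only if it contains a marked $j$-line. Such lines cross, so the marked lines of any one plane have connected union. Since the graph above is connected, (3) follows. ∎

For a power of two $s\geq 2$, the **cube** of side $s$ and center $z\in\mathbb Z^d$ is $(z+[-s/2,s/2)^d)\cap\mathbb Z^d$. Its **triple** is the concentric cube of side $3s$.

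Suppose we are given an integer $J$, an alphabet $\Gamma$, and a set of **codewords** $\mathcal C_s\subset\Gamma^{Q_s}$ for each power of two $s\ge s_0$. A **layer of type** $t\in\mathbb Z/J\mathbb Z$ is a configuration obtained as follows. We choose cubes with pairwise disjoint triples, whose sides $s\geq s_0$ satisfy $\log s\equiv t\pmod J$. We write a codeword on each cube, and a blank symbol everywhere else.

When two layers are compared, a cube of one is **matched** if the other has the same cube with the same codeword.

**Proposition 3.2.** *There exist $J\ge2$, $\Gamma$, $s_0$, $c>0$ and sets $\mathcal C_s$ with $|\mathcal C_s|\ge2^{cs^{d-1}}$ such that the following holds for any two layers $y,y'$ of the same type. To each unmatched cube $Q$ of either layer one can assign a connected set $Z(Q)\subset Q$ with*
$$|Z(Q)|\ge(1-8^{-d})|Q|,$$
*so that the union of these sets is the disagreement set of $y$ and $y'$.*

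*Proof.* Put $\varepsilon=8^{-d}$, and choose $K=2^J$ with $(6/K)^d\le\varepsilon$. Apply Lemma 3.1 with $D=d$ and $q^\varepsilon>16$. After discarding patterns and decreasing $c$, we may assume that at most $2^{s^{d-1}}$ tensors $a$ are used.

We claim that for large $s$ there is a function $b:\{0,\dots,s-1\}^{d-1}\to\mathbb F_q$ such that
$$\big|\{t:(a+b)(t)=(a'+b)(t-w)\}\big|\le\varepsilon s^{d-1}\tag{3.1}$$
for all these tensors $a,a'$ and all nonzero $w\in\mathbb Z^{d-1}$. Here $t$ ranges over the points where both sides are defined.

Indeed, choose $b$ uniformly at random. For fixed $w\ne0$ the differences $b(t)-b(t-w)$ are independent and uniform, because the pairs $\{t,t-w\}$ form disjoint paths. The probability that some instance of (3.1) fails is therefore at most
$$(2s)^{d-1}\,4^{s^{d-1}}\,2^{s^{d-1}}q^{-\varepsilon s^{d-1}}<1 .$$

The codeword associated with $a$ has three parts at the site $u\in Q_s$:

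* the *coarse coordinates* $\lfloor Ku_i/s\rfloor$, for $1\le i\le d$;
* the *diagonal marks*, which record the pairs $i<j$ with $u_i=u_j$;
* the *line symbols* $(a+b)(\hat u_j)$, for $1\le j\le d$.

Let $Q$ be an unmatched cube of $y$, of side $s$. We shall find a component $Z(Q)$ of $Q\cap\{y\ne y'\}$ which has the required size and satisfies the following.

> $(*)$ $Z(Q)$ contains every disagreement site in $Q$, except possibly those where the only differences are diagonal marks present in $y'$ and absent in $y$.

This suffices, since an exceptional site is covered when the roles of $y$ and $y'$ are exchanged.

*Case 1: $Q$ is also a cube of $y'$.* The disagreement set in $Q$ is the support of a nonzero pattern of $\mathcal A_s$, and Lemma 3.1 applies.

*Case 2: $Q$ meets a cube $Q'=Q+v$ of $y'$ with $v\ne0$.* Then $Q$ lies in the triple of $Q'$, so it meets no other cube of $y'$. Fix $i$ with $v_i\ne0$.

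For each $j$ with $v_j\ne0$, let $F_j$ be a face of $Q$ normal to $e_j$ and disjoint from $Q'$. For each $j$ with $v_j=0$, let $F_j$ be the diagonal $\{u_i=u_j\}$ of $Q$, which misses the corresponding diagonal of $Q'$. Each $F_j$ is connected, consists of disagreement sites, meets $F_i$, and meets every $j$-line of $Q$. Let $Z(Q)$ be the component containing these sets.

A difference caused by a blank, a coarse coordinate or a line symbol persists along some whole $j$-line of $Q$. The site therefore belongs to $Z(Q)$. If the mark $(k,l)$ is present in $y$ and absent in $y'$ at a site of $Q\cap Q'$, then $v_k\ne v_l$. That whole diagonal of $Q$ then disagrees, and it meets $F_i$. This proves $(*)$.

Finally, for $j\ne i$ we have $\hat v_j\ne0$. By (3.1), at least a proportion $1-\varepsilon$ of the $j$-lines of $Q$ disagree entirely.

*Case 3: every cube of $y'$ which meets $Q$ has side at least $Ks$ or at most $s/K$.* Since the layers have the same type, this is the only remaining case. Let $E$ be the set of sites of $Q$ at which $y'$ is not blank and all coarse coordinates agree.

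Let $Q'$ be a cube of $y'$ of side $s'$ meeting $Q$. In each direction, the coarse coordinate of the larger cube takes at most two consecutive values over the range of the smaller one. Thus $E\cap Q'$ is a product of sets, each contained in an interval of length $2\min(s,s')/K$. It follows that $E$ is a union of pairwise nonadjacent boxes, all of whose sides are shorter than $s$.

If some $Q'$ is larger than $Q$, it is the only cube of $y'$ meeting $Q$. Otherwise the cubes $Q'$ are disjoint subsets of the triple of $Q$. In both situations $|E|\le(6/K)^d|Q|\le\varepsilon|Q|$.

Let $B$ be one of the boxes forming $E$. The set $Q\cap\partial B$ is a union of faces of the box $Q\cap(B\cup\partial B)$, with at least one face in each direction. It is thus connected, and it is disjoint from $E$. Paths in $Q$ can be rerouted around each $B$, so $Q\setminus E$ is connected. Let $Z(Q)$ be the component containing it.

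Consider a disagreement at a site of $B$ which is not exceptional in $(*)$. If the $j$-th line symbols differ, move in direction $\pm e_j$. If the mark $(k,l)$ is present only in $y$, move in direction $\pm(e_k+e_l)$. The difference persists while we stay in $B$. In either case the line has $s$ sites in $Q$, so it reaches $Q\cap\partial B$. This proves $(*)$. ∎

We call two cubes of sides $s\le s'$ **linked** if $s'\le2s$ and their centers are within distance $s/4$. They then have at least $(s/2)^d$ common sites. Since $8^{-d}(1+2^d)<2^{-d}$, we obtain the following.

**Remark 3.3.** If $Q$ and $Q'$ are linked unmatched cubes, possibly from different pairs of layers, then $Z(Q)\cap Z(Q')\neq\varnothing$.

## 4. Markov models below the area law

In this section we prove Theorem 1.1(1). Fix a free action $T$ on $(X,\mu)$ and a number $\alpha$ with $\kappa(T)<\alpha<d-1$. Choose $\theta<1$ and $\gamma$ such that
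$$\max\{1/2,\ \alpha/\theta,\ d-1/\theta\}<\gamma<d-1.$$
By a *random set* we mean a subset of $\mathbb Z^d$ which depends measurably and equivariantly on $x\in X$.

### 4.1. Markers of small entropy

Markers obtained from Rokhlin's lemma may have a very large coding radius, and hence too much entropy at intermediate scales. The next lemma controls all scales at once.

**Lemma 4.1.** *For every large enough $R$ and every $\varepsilon>0$ there is a random set $N$ such that:*

1. *distinct points of $N$ are at distance greater than $R$;*
2. *$N$ meets $B_{5R}$ with probability at least $1-\varepsilon$;*
3. *$H(N\cap Q_n)\le n^\gamma$ for every $n\ge R$.*

*Proof.* By freeness, there is a partition $\mathcal P$ with $H_n(\mathcal P)=O(n^\alpha)$ whose name $\xi$ satisfies
$$\mu\big(\xi_0=\xi_v\text{ for some }0<|v|\le2R\big)\le\varepsilon/6 .$$
Let $M$ be an integer which is very large in terms of $R$, $\varepsilon$ and $\mathcal P$. For $z\in\mathbb Z^d$, let $w_z$ be the pattern $u\mapsto\xi_{z+u}$ on $B_{6dM}$.

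*Periods.* A vector $v$ is a period of a pattern $w$ if $w(u)=w(u+v)$ whenever both sides are defined. Let $L(w)$ be the group generated by the periods of $w$ of length at most $3M$. Call $w$ *good* if $L(w)$ has no nonzero vector of length at most $2R$.

The Steinitz lemma [9] says that vectors of norm at most $1$ in a $d$-dimensional normed space, with sum zero, can be ordered so that all partial sums have norm at most $d$. Suppose $v\in L(w)$ and $|v|\le2R$. Apply the lemma to $-v$ together with periods summing to $v$, and rotate the order so that $-v$ comes last. This gives a walk from $0$ to $v$ inside $B_{6dM}$ whose steps are periods. Hence $w(0)=w(v)$. Therefore $w_0$ is good with probability at least $1-\varepsilon/6$.

*Lattices.* For each good $w$ we choose a full-rank lattice $\widetilde L(w)\subset\mathbb R^d$ containing $L(w)$, with minimal distance at least $2R$ and covering radius at most $4R$. It exists by an argument of Rogers [18]. First extend $L(w)$ to a full-rank lattice $L$ by adding long vectors orthogonal to it. As long as some $z\in\frac12L$ is at distance at least $2R$ from $L$, replace $L$ by $L\cup(z+L)$. Each step halves the covolume, so the process stops. The covering radius $\rho$ then satisfies $\rho\le\rho/2+2R$.

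*Labels.* Let $p_u(w)$ be the proportion of sites $z\in u+B_M$ with $w_z=w$. We select a pattern by correlated sampling, as in [11, 14]. Take independent standard exponential variables $E_w$, and let $W(u)$ minimize $E_w/p_u(w)$. Given $x$, the law of $W(u)$ is $p_u$, and
$$\mathbb P\big(W(u)=W(u')=w\big)\ge\frac{\min(p_u(w),p_{u'}(w))}{\sum_{w'}\max(p_u(w'),p_{u'}(w'))}.$$
For adjacent $u,u'$ this gives $\mathbb P(W(u)\ne W(u'))\le\|p_u-p_{u'}\|_1\le C/M$, with $C$ depending only on $d$.

By Markov's inequality we can fix the numbers $E_w$ so that the same bound, with a larger $C$, holds for the measure $\mu$, and so that $W(0)$ is good with probability at least $1-\varepsilon/2$. Ties are broken by a fixed order on patterns.

The *label* of $u$ is the pair $(w,z+L(w))$, where $w=W(u)$ and $z\in u+B_M$ satisfies $w_z=w$. Two occurrences of $w$ within distance $3M$ differ by an element of $L(w)$. Thus the label is well defined, and adjacent sites with the same value of $W$ have the same label. If $w$ is good, the label determines the set
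$$S=\lfloor z+\widetilde L(w)\rfloor\subset\mathbb Z^d,$$
where integer parts are taken coordinatewise.

Put $u$ in $N$ if the label is constant on $u+B_R$, its pattern is good, and $u$ belongs to its set $S$. Then (1) holds. If the label is constant and good on $B_{6R}$, then $N$ meets $B_{5R}$. This gives (2) for large $M$.

*Entropy.* Suppose first that $n\ge M^\theta$. The set $N\cap Q_n$ is determined by $\xi$ on a cube of side $Cn^{1/\theta}$. Its entropy is $O_{\mathcal P}(n^{\alpha/\theta})$, which is at most $n^\gamma$ when $M$ is large.

Now let $R\le n<M^\theta$, and put $Q'=Q_n+B_R$. In the rest of the proof the constants depend only on $d$.

There are at most $n^C$ possible sets $S\cap Q'$. Indeed, $\widetilde L(w)$ has covolume at least $1$ and a basis $g_1,\dots,g_d$ of length at most $Cn$, and its coset has a representative $z$ of length at most $4n$. By Cramer's rule, only the points $z+\sum a_ig_i$ with $|a_i|\le Cn^d$ matter. So $S\cap Q'$ is determined by the signs of $n^C$ fixed affine functions of $(z,g_1,\dots,g_d)\in\mathbb R^{d(d+1)}$. These have only polynomially many sign patterns.

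Let $b$ be the number of adjacent pairs in $Q'$ with different labels. Deleting these edges leaves at most $b+1$ components. We can describe $N\cap Q_n$ by listing the deleted edges and giving, for each component, either its set $S\cap Q'$ or the information that its pattern is not good. Hence
$$H(N\cap Q_n)\le C(1+\mathbb Eb)\log n\le C\Big(1+\frac{n^d}M\Big)\log n\le C(1+n^{d-1/\theta})\log n .$$
This is at most $n^\gamma$ if $R$ is large enough. ∎

### 4.2. A hierarchy of cubes

Choose $\gamma'\in(\gamma,d-1)$, then $\beta<1$, and then $\eta\in(0,1/8)$, so that
$$\beta(d-1)>(1+\eta)\gamma',\qquad \beta(1+\eta)^3<1.\tag{4.1}$$
Let $n_0$ be large, and put $n_k=n_0^{(1+\eta)^k}$ for $k\geq -3$. Let $m_k$ be the power of two in $[n_k^\beta,2n_k^\beta)$. We may assume that the $m_k$ increase strictly and that $100m_k\le n_{k-3}$ for $k\ge0$.

For $k\ge0$, let $N_k$ be given by Lemma 4.1 with $R=n_k$ and $\varepsilon=1/n_k$. Its points are the **markers of level $k$**.

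Choose also an increasing sequence of finite partitions $\mathcal P_k$ which separates the points of a conull set and satisfies $H_n(\mathcal P_k)\le n^\gamma$ for $n\ge n_k$. To obtain it, start with the trivial partition and repeat each term of the sequence from Section 2.2 sufficiently often.

**Territories and children.** The **territory** $V(p)$ of $p\in N_k$ consists of the points $z\in\mathbb R^d$ with $|z-p|\le6dn_k$ which are strictly closer to $p$, in the Euclidean metric, than to any other point of $N_k$. Territories of one level are convex and pairwise disjoint.

For $k\ge1$, a marker $p'\in N_{k-1}$ is a **child** of $p\in N_k$ if
$$|p'-p|\ge n_{k-1}\quad\text{and}\quad p'+[-n_{k-1},n_{k-1}]^d\subset V(p).$$
We then call $p$ the **parent** of $p'$, and $[p',p]$ a **segment of level $k$**. By convexity, the $n_{k-1}$-neighborhood of this segment lies in $V(p)$.

Each marker has at most one parent, and $N_{j-1}$ has intensity at most $Cn_{j-1}^{-d}$. By stationarity, for $1\le r\le n_j$,
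$$\mathbb E\,\#\{\text{segments of level }j\text{ within distance }r\text{ of }0\}\le C\,n_j\,r^{d-1}n_{j-1}^{-d}.\tag{4.2}$$
If $r=O(n_{j-3})$, the right side is $O(n_{j-1}^{-\eta/2})$, because $\eta-1+(1+\eta)^{-2}\le-\eta/2$.

**Clusters.** Let $p\in N_k$ with $k\ge1$. For a child $p'$ and a point $z\in[p',p]$, let $s$ be the largest power of two not exceeding
$$\min\big\{m_k,\ \max\{m_{k-1},|z-p'|/10\}\big\}.$$
Take the cube of side $s$ centered at the point of $p+(s/8)\mathbb Z^d$ obtained by rounding each coordinate of $z$ to the nearest value, with a fixed rule for ties. The **cluster** of $p$ is the finite set of all these cubes, together with the cube of side $m_k$ centered at $p$.

Nearby points of a segment give linked cubes. So any two cubes of a cluster are joined by a chain of linked cubes of that cluster. If $k\ge2$, the cube arising from $z=p'$ is linked to the central cube of the cluster of $p'$.

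The **color** of a cube of side $s$ and center $u$ in the cluster of $p$ is
$$\Big(k\bmod3,\ \ \mathbf 1_{\{s=m_k\}},\ \ \log s\bmod J,\ \ \tfrac8s(u-p)\bmod32\Big),$$
where $J$ is given by Proposition 3.2. There are finitely many colors.

A marker of level $k\ge1$ is **clear** if, for every $j\ge k+3$, its distance to all segments of level $j$ exceeds $7dn_{j-3}$.

**Lemma 4.2.** *Among the cubes in the clusters of clear markers, any two of the same color have disjoint triples.*

*Proof.* The triples in the cluster of $p$ lie in $V(p)$. This settles the case of different clusters of the same level.

Suppose the levels are $k$ and $j\ge k+3$. We shall only use clusters of markers having at least one child, and we include this requirement in the definition of a clear marker. The triples of level $j$ then lie within distance $2m_j$ of segments of level $j$. Those of level $k$ lie within distance $6dn_k$ of a clear marker. They are therefore disjoint.

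Finally, consider two cubes of one cluster. If they have the same side $s$, their centers are at least $4s$ apart. Otherwise their sides satisfy $4s\le s'<m_k$. The center of the smaller cube is within $21s$ of a child. The center of the larger one is at least $9s'$ from every child, since children are more than $n_{k-1}\ge100m_k$ apart. The centers are thus more than $3s'$ apart. ∎

### 4.3. Records

Put $A=12d^2$. The **data of level $k$** consist of the $\mathcal P_k$-name, the sets $N_0,\dots,N_k$, and the subsets of clear markers of levels $1,\dots,k$. The **record** of $p\in N_k$ is the restriction of these data to $p+B_{An_k}$, translated to the origin.

The record of $p$ determines, relative to $p$, its territory, its children and its colored cluster. It also determines the records of its children, and which of them are clear.

**Lemma 4.3.** *There are sets $\mathcal L_k$ of records, with $\log|\mathcal L_k|\le2n_k^{\gamma'}$, such that almost surely the following holds. For all large $k$, the origin lies in the territory of a clear marker $p_k\in N_k$ whose record is in $\mathcal L_k$, and $p_k$ is a child of $p_{k+1}$.*

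*Proof.* We first bound the entropy of the data of level $k$ on $B_{2An_k}$. They are determined by:

* the $\mathcal P_k$-name and the sets $N_0,\dots,N_k$ on $B_{Cn_k}$;
* for each $j>k$, the segments of level $j$ within distance $C(n_k+n_{j-3})$ of the origin.

The first item has entropy $O(kn_k^\gamma)$. A segment in the second item can be described, together with its level, by $O(\log n_j)$ bits. By (4.2), the expected number of such segments is $O(n_k^{2\eta})$ for $j=k+1,k+2$, and $O(n_{j-1}^{-\eta/2})$ for $j\geq k+3$. As $2\eta<\gamma$, the total entropy is $O(kn_k^\gamma)$.

Thus some set of at most $2^{n_k^{\gamma'}}$ values contains the data on $B_{2An_k}$, except with probability $O(kn_k^{\gamma-\gamma'})$. Let $\mathcal L_k$ consist of the records of markers in $N_k\cap B_{An_k}$ which occur in these values. It has the required size if $n_0$ is large.

With probability at least $1-1/n_k$, the origin lies in the closure of a territory of level $k$. Each territory is convex and has diameter $O(n_k)$. By stationarity, the probability that the origin is within $7dn_{k-1}$ of the boundary of such a territory, or of a point of $N_k$, is $O(n_{k-1}/n_k)$. By (4.2), the probability that a segment of level $j$ passes within $13dn_{j-3}$ of the origin is $O(n_{j-1}^{-\eta/2})$.

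All these probabilities are summable. By the Borel–Cantelli lemma, for all large $k$ the marker $p_k$ exists, has $p_{k-1}$ as a child, is clear, and has its record in $\mathcal L_k$. ∎

We can now assemble the model.

*Proof of Theorem 1.1(1).* Call a marker of level $k\ge1$ **active** if it has an infinite line of ancestors, and if it and all its ancestors are clear and have their records in the sets $\mathcal L_j$ of their respective levels.

The **message** of a cube in the cluster of an active marker $p\in N_k$ consists of $k$, the record of $p$, and the position of $p$ relative to the cube. A given side $s$ occurs for at most two values of $k$, and for these $s\ge m_{k-1}$. By (4.1), if $n_0$ is large, then $s\geq s_0$ and there are at most $2^{cs^{d-1}}$ possible messages for cubes of side $s$. Fix an injection from them into $\mathcal C_s$.

For each color, write the encoded messages on the cubes of that color in the clusters of active markers. By Lemma 4.2 this is a layer, and its type depends only on the color. Let $\Phi(x)$ be the tuple of all these layers. Then $\Phi$ is a measurable equivariant map into a full shift over a finite alphabet.

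The configuration $\Phi(x)$ determines its cubes, which are the components of the nonblank sites of each layer. It therefore determines their messages. By Lemma 4.3, the markers $p_k$ are active for all large $k$, so $\Phi(x)$ determines $\mathcal P_k(x)$ for all large $k$. Thus $\Phi$ is injective on a conull set, and it is an isomorphism onto the shift with the measure $\Phi_*\mu$.

It remains to show that the image of $\Phi$ is frozen. Suppose that $\Phi(x)$ and $\Phi(x')$ differ at $v$. By Proposition 3.2, $v\in Z(Q)$ for an unmatched cube $Q$. Say $Q$ belongs to the cluster of a marker $p$ which is active for $x$.

We claim that every cube in the clusters of $p$ and of its ancestors is unmatched. Suppose that a cube in the cluster of such a marker $\bar p$ is matched. Its message shows that $\bar p$ is also active for $x'$, with the same level and the same record. The record of an active marker determines its active children and their records. Descending from $\bar p$ to $p$, we find that $p$ is active for $x'$ and has the same record. But then $Q$ occurs for $x'$ with the same color and message, which is a contradiction.

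By Remark 3.3, the sets $Z(\cdot)$ of all these cubes have connected union. This union is infinite, contains $v$, and consists of disagreement sites. Hence the image of $\Phi$ is frozen, and so is the support of $\Phi_*\mu$. ∎

## 5. Topological Markov covers

In this section we prove Theorem 1.2. Since only a factor map is required, we may add a dyadic grid to the system.

Call two admissible patterns on a cube **equivalent** if they have the same extender set. Replacing a subpattern by an equivalent one does not change the class of the larger pattern.

*Proof of Theorem 1.2.* Let $\mathcal F$ be the set of linear forms $v_i$ and $v_i+v_j$, $i\ne j$. Let $\mathbb Z_2$ denote the $2$-adic integers, and put
$$\Omega=\{\omega\in\mathbb Z_2^d:\ell(\omega)\notin\mathbb Z\text{ for all }\ell\in\mathcal F\}.$$
The **cells of level $k$** for $\omega$ are the sets $u+Q_{2^k}$ with $u+\omega\equiv0\pmod{2^k}$. For $\omega\in\Omega$, the cells containing a given site exhaust $\mathbb Z^d$.

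*Messages.* Let $k_0$ be large and let $x\in X$. The message of a cell of level $k_0$ is the pattern of $x$ on it. The message of a cell of higher level is the tuple of classes of the patterns on its $2^d$ children. In both cases, the message determines the class of the pattern on the cell.

Conversely, suppose that every cell of level at least $k_0$ is assigned the message of some admissible pattern. Call the assignment *consistent* if the class determined by each message is the one listed for that cell in its parent's message. The patterns of level $k_0$ then define a configuration. By induction, its restriction to each cell is admissible and has the assigned message. So every consistent assignment comes from a point of $X$.

*Walls.* Use Lemma 3.1 with $D=d-1$ and $\varepsilon=1/3$. By the hypothesis, if $k_0$ is large we can choose integers $0\le a_k\le k-1$, for $k>k_0$, such that
$$\sum_{k>k_0}2^{-a_k}\le1,\qquad c\,2^{-a_k}2^{(k-1)(d-1)}\ge2^d\log e_X(2^{k-1}).$$
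By Kraft's inequality there are pairwise disjoint cosets $R_k$ of the subgroups $2^{a_k}\mathbb Z_2$.

For $p\in\{1,2\}$, the **$p$-walls** of a cell $G$ of level $k>k_0$ are its slices $G\cap\{v_p=t\}$ with $t+\omega_p\in R_k$. Every site lies on at most one $p$-wall. The cell has $2w_k$ walls in each of the two directions, where $w_k=2^{k-1-a_k}$.

Encode the messages of level $k$ injectively by $w_k$-tuples of elements of $\mathcal A_{2^{k-1}}$. On the $r$-th $p$-wall of $G$, write the entry of index $r\bmod w_k$ of the encoded message, extended periodically.

*The cover.* For nonzero $t\in\mathbb Z_2$, let $\tau(t)$ be the odd part of $t$ modulo $4$. The configuration $y(\omega,x)$ carries at $v$:

* the *grid symbols* $v+\omega\bmod2^{k_0}$ and $\tau(\ell(v+\omega))$, for $\ell\in\mathcal F$;
* the message of the cell of level $k_0$ containing $v$;
* for $p=1,2$, the symbol written on the $p$-wall through $v$, or a blank if there is none.

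Let $Y_0$ be the set of these configurations, and let $Y$ be its closure. Then $Y$ is a subshift, and a one-block code maps it onto $X$.

Suppose that a cell $G$ is given two different messages. Let $Z(G)$ be the set of sites where the symbols written for $G$ differ. At level $k_0$ this is all of $G$. We claim that

> $(**)$ $Z(G)$ is connected and contains a whole $j$-line of $G$ for some $j$. It meets $Z(G')$ whenever $G'$ is a child of $G$ whose messages also differ.

On each wall whose entries differ, the disagreement set is connected by Lemma 3.1, and it contains more than half of the lines in each direction of the wall. Take such a $1$-wall and such a $2$-wall. The $2$-lines of the first and the $1$-lines of the second are both indexed by $(v_3,\dots,v_d)$. Two disagreeing lines thus have the same index, and they cross. This proves that $Z(G)$ is connected.

Each child $G'$ contains a full period of every entry of the encoded message of $G$. So $Z(G)$ meets $G'$, which suffices at level $k_0$. At higher levels the same crossing argument applies to a $1$-wall of $G'$ and a $2$-wall of $G$. This proves $(**)$.

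*The Markov property.* Let $y=y(\omega,x)$ and $y'=y(\omega',x')$, and let $D$ be a finite component of their disagreement set. We show that the configuration equal to $y'$ on $D$ and to $y$ elsewhere lies in $Y_0$. Exchanging components one at a time and passing to the closure then shows that $Y$ is a topological Markov field.

Let $i\le\infty$ be maximal with $\omega\equiv\omega'\pmod{2^i}$. We have $i\ge k_0$, as otherwise every site disagrees. The cells and walls of levels at most $i$ are the same for $\omega$ and $\omega'$. A difference in a grid symbol extends over a level set of some $\ell\in\mathcal F$, which is infinite and connected. Hence the grid symbols agree on $D$.

If $i<\infty$, then $D$ contains no whole $j$-line of a cell of level $i$. Indeed, there is $\ell\in\mathcal F$ such that $\ell(e_j)=1$ and $\ell(\omega-\omega')$ has valuation exactly $i$. Such a line contains a site $v$ with $\ell(v+\omega)\equiv2^{i-1}\pmod{2^i}$. At that site $\tau(\ell(v+\omega))\ne\tau(\ell(v+\omega'))$.

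A difference in a wall symbol which involves a wall of level greater than $i$ persists along a whole line of the cell of level $i$. It therefore cannot occur in $D$.

Let $\mathcal G$ be the family of cells $G$ of levels at most $i$ whose messages differ and for which $Z(G)$ meets $D$. By $(**)$ and the preceding paragraphs, $D=\bigcup_{G\in\mathcal G}Z(G)$, and all cells of $\mathcal G$ have level less than $i$. Moreover, a parent or child of a member of $\mathcal G$ either belongs to $\mathcal G$ or has the same message for $x$ and $x'$.

Assign to the cells in $\mathcal G$ their messages for $x'$, and to all other cells of $\omega$ their messages for $x$. By the last observation this assignment is consistent, so it comes from some $x''\in X$. The configuration $y(\omega,x'')$ equals $y'$ on $D$ and $y$ elsewhere, as required.

*Entropy.* On a cell of level $K>k_0$, the pattern of $x$ determines all symbols written for levels at most $K$. The grid symbols have $\exp(O(2^K))$ possibilities. Walls of higher levels occupy at most $2^{K+1}$ slices of the cell, each with $\exp(O(2^{K(d-2)}))$ possibilities. Writing $\mathcal B_n(X)$ for the set of patterns of $X$ on $Q_n$, we get
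$$h_{\rm top}(Y)\le2^{-Kd}\log|\mathcal B_{2^K}(X)|+O(2^{-K}).$$
Letting $K\to\infty$ gives $h_{\rm top}(Y)\le h_{\rm top}(X)$. The reverse inequality holds for every factor. ∎

## 6. The area law: results and examples

Parts (2) and (3) of Theorem 1.1 follow from Proposition 6.1 and Examples 6.2 and 6.3 below. The proposition is the standard boundary estimate. By a *coordinate subaction* we mean the restriction of the action to one of the subgroups $\{v_j=0\}\cong\mathbb Z^{d-1}$.

**Proposition 6.1.** *Let $\mathcal P$ be the partition by the symbol at the origin in a Markov random field of zero entropy. Then $H_n(\mathcal P)=O(n^{d-1})$. If all coordinate subactions have zero entropy, then $H_n(\mathcal P)=o(n^{d-1})$.*

*Proof.* Let $y$ be the field and $h$ its entropy. By the Markov property, and the chain rule along a tiling by translates of $Q_n$,
$$H(y_{Q_n}\mid y_{\partial Q_n})=H(y_{Q_n}\mid y_{\mathbb Z^d\setminus Q_n})\le n^dh=0 .$$
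Thus $H_n(\mathcal P)\le H(y_{\partial Q_n})$. Both assertions follow, since $\partial Q_n$ is a union of $2d$ faces of side $n+2$. ∎

**Example 6.2** (exponent $d-1$, Markov). Give every axis-parallel line of $\mathbb Z^d$ an independent fair bit, and let each site carry the bits of the $d$ lines through it. The support is frozen, so this is a Markov random field. The action is free and ergodic, and its exponent is at most $d-1$.

The coordinate subactions have positive entropy. Partitions with $H_n=o(n^{d-1})$ have zero entropy for these subactions, so they cannot generate. Hence the exponent equals $d-1$.

For the next two examples, let $I$ be an infinite set of nonnegative integers. Given $\omega\in\mathbb Z_2^d$, say that $u$ and $v$ are in the same **$I$-class** if the binary digits of $u+\omega$ and $v+\omega$ agree, in every coordinate, at all positions outside $I$. Put $r_k=|\{0,\dots,k-1\}\setminus I|$. A cell of level $k$ meets exactly $2^{dr_k}$ classes, each in the same number of sites.

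**Example 6.3** (exponent $d-1$, not Markov). Let $I$ be the set of nonnegative multiples of $d$, so that $2^{dr_k}\asymp2^{k(d-1)}$. Choose $\omega$ according to Haar measure, give each $I$-class an independent fair bit, and let $\xi_v$ be the bit of the class of $v$. Let $T$ be the natural action on the pairs $(\omega,\xi)$.

The action is free because it extends the odometer. It is ergodic because each class has density zero: given $\omega$, the bits in a finite window and in its translate by $v$ are independent for all $v$ outside a set of density zero.

The partitions by $(\omega\bmod2^j,\xi_0)$ and their translates generate, and they satisfy $H_n=O(n^{d-1})$. A face of side $2^k$ meets only $O(2^{(d-1)r_k})=o(2^{k(d-1)})$ classes, and specifying the cells of level $k$ costs $O(k)$ bits. So all coordinate subactions have zero entropy.

Suppose that $T$ is isomorphic to a Markov random field, with generator $\mathcal P$. By Proposition 6.1, $H_n(\mathcal P)=o(n^{d-1})$. Let $h_2$ be the binary entropy function, and take $\delta>0$ with $2^d\delta<1/2$ and $h_2(2^d\delta)\le1/2$. For some $r$, a function of the $\mathcal P$-name on $B_r$ predicts $\xi_0$ with error probability at most $\delta$.

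The cube $Q_{2^{k+1}}$ contains a cell of level $k$, chosen as a function of $\omega$. The expected proportion of wrong predictions in this cell is at most $2^d\delta$. Given $\omega$, the cell carries $2^{dr_k}$ independent bits, all with the same multiplicity. Fano's inequality and the concavity of $h_2$ give
$$2^{dr_k}\le H_{2^{k+1}+2r}(\mathcal P)+2^{dr_k}h_2(2^d\delta).$$
This contradicts $H_n(\mathcal P)=o(n^{d-1})$. So $T$ has no Markov model, and $\kappa(T)=d-1$ by Theorem 1.1(1).

**Example 6.4** (no Markov cover). Let $d-1<\alpha<d$, and choose $I$ with $2^{dr_k}\asymp2^{k\alpha}$. Let $X$ consist of the binary configurations which are constant on the $I$-classes of some $\omega\in\mathbb Z_2^d$. This is a subshift, and
$$\log e_X(n)\le\log|\mathcal B_n(X)|\asymp n^\alpha.$$

It has no off-diagonal asymptotic pairs. Indeed, let $x,x'\in X$ differ at finitely many sites, with parameters $\omega,\omega'$, and fix $v$. For $k\in I$, let $a=\pm2^ke_1$ flip the $k$-th digit of $v_1+\omega_1$, and let $b=\pm2^ke_2$ flip that of $v_2+\omega'_2$. If $k$ is large, then
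$$x_v=x_{v+a}=x'_{v+a}=x'_{v+a+b}=x_{v+a+b}=x_{v+b}=x'_{v+b}=x'_v .$$

Suppose that $X$ is a factor of a subshift $Y$ with the strong TMP. After recoding, $Y$ is a topological Markov field and the factor map is a one-block code. If two points of $Y$ agree on $\partial Q_n$, their images must agree on $Q_n$, since otherwise patching would produce an off-diagonal asymptotic pair in $X$. This gives $\log|\mathcal B_n(X)|=O(n^{d-1})$, a contradiction.

## 7. Applications

### 7.1. Smooth and algebraic actions

**Corollary 7.1.** *Each of the following p.m.p. actions, if free, is isomorphic to a finite-state Markov random field:*

1. *for $d\ge3$, any $\mathbb Z^d$-action by Lipschitz homeomorphisms of a compact metric space of finite upper box dimension, with any invariant measure;*
2. *for $d\ge2$, any $\mathbb Z^d$-action by translations of a compact nilmanifold, and any ergodic $\mathbb Z^d$-action with discrete spectrum.*

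Part (1) includes commuting diffeomorphisms of compact manifolds, and in particular commuting toral automorphisms.

*Proof.* Suppose the space has finite upper box dimension, and that for $v\in Q_n$ the map $T^v$ has Lipschitz constant at most $L_n=\exp(Cn^a)$, where $a>0$. We show that $\kappa(T)\le a$.

A monotone function is differentiable almost everywhere. So for each center $z$ and almost every radius $r$,
$$\mu\{x:|\operatorname{dist}(x,z)-r|\le t\}=O(t).$$
The partitions $\mathcal P$ into such a ball and its complement generate the $\sigma$-algebra.

Divide the space into $\exp(O(n^a))$ sets of diameter at most $n^{-d}/L_n$, and choose a point in each. On $Q_n$, the $\mathcal P$-name of $x$ differs from that of the chosen point of its set at $O(1)$ sites on average. Hence $H_n(\mathcal P)=O(n^a+\log n)$.

In (1) we can take $a=1<d-1$. For translations of a nilmanifold the Lipschitz constants grow polynomially, so $\kappa(T)=0$. An ergodic action with discrete spectrum is generated by factors which act by rotations of the circle, so again $\kappa(T)=0$. Now apply Theorem 1.1. ∎

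### 7.2. Actions of positive entropy

**Corollary 7.2.** *Let $T$ be free and ergodic with $\kappa(T)<d-1$, and let $0<h<\infty$. The product of $T$ with the Bernoulli shift of entropy $h$ is isomorphic to a finite-state Markov random field. In particular, $T$ is the Pinsker factor of such a field of entropy $h$.*

*Proof.* Take the product of the field from Theorem 1.1 with an independent finite-state i.i.d. field of entropy $h$. ∎

**Corollary 7.3.** *Let $X$ satisfy the hypothesis of Theorem 1.2. Then every measure of maximal entropy on $X$ is the image of a finite-state Markov random field of the same entropy under a one-block code.*

*Proof.* Lift the measure to an invariant measure $\nu$ on the topological Markov field $Y$ of Section 5. Since the topological entropies agree, $\nu$ has maximal entropy. The Lanford–Ruelle theorem for subshifts with the topological Markov property [2] says that, given the configuration outside a finite set $A$, such a measure is uniform on the admissible fillings of $A$. In $Y$, this set of fillings depends only on the symbols on $\partial A$. ∎

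Example 6.3 excludes an isomorphism at the critical exponent, but it does not exclude a Markov cover. We do not know the answer to the following question.

**Question 7.4.** Is every $\mathbb Z^d$-subshift with $\log e_X(n)=O(n^{d-1})$ a factor of a subshift with the strong TMP?

## References

1. S. Barbieri, F. García-Ramos and H. Li. Markovian properties of continuous group actions: algebraic actions, entropy and the homoclinic group. arXiv:1911.00785.
2. S. Barbieri, R. Gómez, B. Marcus and S. Taati. Equivalence of relative Gibbs and relative equilibrium measures for actions of countable amenable groups. *Nonlinearity* 33 (2020).
3. T. Barthel, M. Kliesch and J. Eisert. Real-space renormalization yields finite correlations. *Phys. Rev. Lett.* 105 (2010).
4. A. Callard. *Soficity of multidimensional subshifts.* PhD thesis, Université de Caen, 2025.
5. N. Chandgotia, G. Han, B. Marcus, T. Meyerovitch and R. Pavlov. One-dimensional Markov random fields, Markov chains and topological Markov fields. *Proc. Amer. Math. Soc.* 142 (2014).
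6. N. Chandgotia and T. Meyerovitch. Markov random fields, Markov cocycles and the 3-colored chessboard. *Israel J. Math.* 215 (2016).
7. B. Durand, A. Romashchenko and A. Shen. Fixed-point tile sets and their applications. *J. Comput. System Sci.* 78 (2012).
8. N. Friedman and D. Ornstein. On isomorphism of weak Bernoulli transformations. *Adv. Math.* 5 (1970).
9. V. Grinberg and S. Sevast'yanov. Value of the Steinitz constant. *Funct. Anal. Appl.* 14 (1980).
10. C. Hoffman. A Markov random field which is K but not Bernoulli. *Israel J. Math.* 112 (1999).
11. T. Holenstein. Parallel repetition: simplification and the no-signaling case. *Theory Comput.* 5 (2009).
12. S. Kass and K. Madden. A sufficient condition for non-soficness of higher-dimensional subshifts. *Proc. Amer. Math. Soc.* 141 (2013).
13. A. Katok and J.-P. Thouvenot. Slow entropy type invariants and smooth realization of commuting measure-preserving transformations. *Ann. Inst. H. Poincaré Probab. Statist.* 33 (1997).
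14. J. Kleinberg and É. Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. *J. ACM* 49 (2002).
15. F. Ledrappier. Un champ markovien peut être d'entropie nulle et mélangeant. *C. R. Acad. Sci. Paris* 287 (1978).
16. N. Ormes and R. Pavlov. Extender sets and multidimensional subshifts. *Ergodic Theory Dynam. Systems* 36 (2016).
17. D. Ornstein and B. Weiss. Every transformation is bilaterally deterministic. *Israel J. Math.* 21 (1975).
18. C. A. Rogers. A note on coverings and packings. *J. London Math. Soc.* 25 (1950).
19. L. B. Westrick. Seas of squares with sizes from a $\Pi^0_1$ set. *Israel J. Math.* 222 (2017).
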